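\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=1.15in]{geometry}

\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\K}{\mathbb K}
\newcommand{\PP}{\mathbb P}
\newcommand{\bk}{\mathbf k}
\newcommand{\eps}{\varepsilon}
\newcommand{\ol}{\overline}
\DeclareMathOperator{\mult}{mult}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lm}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\title[Paucity from Conditional Uniqueness]{Paucity for Diagonal Systems with Arbitrary Exponents from Conditional Uniqueness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the Diophantine systems
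$$
x_1^{k_l}+\dots+x_s^{k_l}=y_1^{k_l}+\dots+y_s^{k_l},\qquad 1\le l\le t,
$$
with arbitrary exponents $k_1<\dots<k_t$. We prove that for $s=t+1$ almost all positive solutions are diagonal, as long as $k_1\cdots k_t\ge 10$. Together with known results on eighteen small systems, this solves the paucity problem with $s=t+1$ for every choice of exponents. For large $t$ we reach $s\le t\log t/(10\log\log t)$, again for all exponents. For one equation of degree $d$, we relax the condition $d\ge(2s-1)^{4s-2}$ of Salberger and Wooley to $d\ge (C\log s)^{4s}$. The main technical contribution is a version of the determinant method in which one application of the pigeonhole principle lowers the dimension by many units. It is combined with a conditional uniqueness property of power sums.
\end{abstract}

\maketitle

\section{Introduction}

In 1963, Christopher Hooley proved that almost all sums of two positive cubes have only one such representation, up to order \cite{Ho}. The equation $x_1^3+x_2^3=y_1^3+y_2^3$ has infinitely many non-trivial solutions, but they are outnumbered by the \emph{diagonal} ones, in which $y$ is a permutation of $x$. This phenomenon is now called \emph{paucity}. In probabilistic terms, it says that a moment of an exponential sum with a few random frequencies has the value predicted by independence of the summands.

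For a system of $t$ equations in $s$ pairs of variables, there are no non-diagonal solutions when $s\le t$ \cite{St}. The classical paucity problem concerns the next case, $s=t+1$. Wooley \cite{Wo1} showed that the total number of solutions then exceeds the diagonal count by at most a factor $X^\eps$, whatever the exponents. Paucity itself has been established one family at a time. It is known for single equations \cite{Ho,HB}, for pairs of equations \cite{Sa2,SkW,TW,VW1,Wo2}, for consecutive exponents $1,\dots,t$ \cite{VW1,VW2}, for consecutive odd exponents \cite{BR,Wo4}, and for certain systems obtained by deleting one equation of high degree from Vinogradov's system \cite{VW2,Wo3}. The results with large $t$ rest on polynomial identities that are special to the exponents at hand.

The general case was left open. In \cite{Wo3}, Wooley asks for the system with exponents $2,3,\dots,k$ when $k\ge4$, for systems with several equations deleted, and for paucity with more variables. The present paper answers these questions (Theorems \ref{thm:main} and \ref{thm:many}).

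Part of our motivation comes from random matrix theory. To prove a local law for matrices with polynomial phases, Adhikari and Lemm \cite{AL} had to count solutions of Vinogradov's system under an off-diagonal condition, which the mean value theorem of \cite{BDG} does not see. They isolate variables on which the two sides of the system are disjoint. They show by the Newton--Girard identities that a block of such variables is determined by the others, and they control the remaining freedom by a dichotomy and a pigeonhole argument. Descartes' rule of signs gives a similar uniqueness statement for arbitrary exponents, which we combine with a $p$-adic determinant.

The closest earlier result for general exponents is due to Salberger and Wooley \cite[Theorem 5.2]{SW}. It gives paucity whenever
\begin{equation}\label{eq:SW}
k_t\ge 2s-1\qquad\text{and}\qquad k_1\cdots k_t\ge(2s-t)^{4s-2t}.
\end{equation}
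Their strategy of iterating the determinant method on subvarieties of large degree is also ours; see \cite{LRT} for a recent related application. Condition \eqref{eq:SW} requires the exponents to be large compared to the number of variables, and so it excludes the systems in Wooley's questions. We remove this restriction by generic slicing when $s=t+1$, and by a more economical iteration in general.

\section{Model and main results}

\subsection{The model}
Throughout, $\bk=(k_1,\dots,k_t)$ consists of integers $1\le k_1<\dots<k_t$, and
$$
\Delta:=k_1\cdots k_t .
$$

\begin{defn}[The counting functions]
Let $J_{s,\bk}(X)$ be the number of integer solutions of
\begin{equation}\label{eq:system}
x_1^{k_l}+\dots+x_s^{k_l}=y_1^{k_l}+\dots+y_s^{k_l},\qquad 1\le l\le t,
\end{equation}
with $1\le x_i,y_i\le X$. Let $T_s(X)=s!X^s+O(X^{s-1})$ be the number of those in which $y$ is a permutation of $x$. We say that \emph{paucity holds} if $J_{s,\bk}(X)=T_s(X)+o(X^s)$.
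\end{defn}

If $\omega_1,\dots,\omega_t$ are independent and uniform on $[0,1]$, then $J_{s,\bk}(X)$ is the $2s$-th absolute moment of $\sum_{x\le X}\exp(2\pi i\sum_l\omega_lx^{k_l})$. Paucity says that this moment is asymptotically Gaussian. Implied constants in bounds for counting functions may depend on $s$, $\bk$ and $\eps$.

\subsection{Main results}

\begin{thm}[Main result]\label{thm:main}
Let $\Delta\ge10$. Then, for every $\eps>0$,
$$
J_{t+1,\bk}(X)=T_{t+1}(X)+O\Big(X^{t+\frac12+\frac{3}{2\sqrt\Delta}+\eps}\Big).
$$
\end{thm}

\begin{thm}[Many variables]\label{thm:many}
There is an absolute constant $t_0$ such that for all $t\ge t_0$, all exponents $\bk$, and all $s\le \frac{t\log t}{10\log\log t}$,
$$
J_{s,\bk}(X)=T_s(X)+O\big(X^{s-t/(\log t)^2}\big).
$$
\end{thm}

\begin{thm}[Equal sums of like powers]\label{thm:like}
There is an absolute constant $C$ such that for all $s\ge2$ and $d\ge(C\log s)^{4s}$,
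$$
J_{s,(d)}(X)=T_s(X)+O\big(X^{s-1/2}\big).
$$
\end{thm}

\begin{rmk}
\begin{enumerate}[label=(\roman*)]
\item The exponent in Theorem \ref{thm:main} is smaller than $t+0.98$ for small $\eps$. The condition $\Delta\ge 10$ holds for all systems with $t\ge4$, and for $\bk=(2,3,\dots,k)$ with $k\ge4$.
\item For the special families in \cite{VW2,Wo3,Wo4}, the error terms found there are far smaller than ours when $t$ is large. The point of Theorem \ref{thm:main} is that it needs no structure in the exponents.
\item In Theorem \ref{thm:many}, even the bound $J_{s,\bk}(X)\ll X^{s+\eps}$ appears to be new for general exponents. Neither translation invariance nor decoupling is used.
\end{enumerate}
\end{rmk}

\subsection{Classification of the systems with paucity}

\begin{cor}\label{cor:all}
For $s=t+1$, paucity holds if and only if $\bk$ is not one of $(1)$, $(2)$ and $(1,2)$.
\end{cor}

\begin{cor}\label{cor:finite}
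Fix $r\ge1$. For $s=t+r$, paucity holds for all but finitely many tuples $\bk$, where the length $t$ is also allowed to vary.
\end{cor}

Both corollaries combine our theorems with earlier results. They are derived in the appendix.

\subsection{Proof strategy}
Put $n=2s$ and $z=(x,y)$. Let $\epsilon_i=1$ for $i\le s$ and $\epsilon_i=-1$ for $i>s$. Then \eqref{eq:system} defines the cone
$$
V=\Big\{z\in\C^n:\ \sum_{i=1}^n\epsilon_iz_i^{k_l}=0\ \text{ for }1\le l\le t\Big\}.
$$
The diagonal solutions fill linear spaces of dimension $s$. The proof has five steps.
\begin{enumerate}
\item Conditional uniqueness and reduction to disjoint solutions
\item Degree bounds for large subvarieties of $V$
\item Pigeonhole principle in residue classes
\item Initial estimate in dimension $s$
\item Iteration over the dimension
\end{enumerate}

The main difficulty lies in step (3). The determinant method of Bombieri--Pila \cite{BP} and Heath-Brown \cite{HB} places the solutions in one residue class on a proper subvariety. Each application has a cost, and about $s$ applications are needed. We prove a dichotomy instead. Either polynomials vanish to very high order at a generic point, and then an application is almost free. Or they do not, and then a single application lowers the dimension by a large amount.

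Several ingredients come from elsewhere. The use of multiplicities in $p$-adic determinants is due to Salberger \cite{Sa1}, and average vanishing orders appear in this context in \cite{Li}. Differentiating at a generic point is a standard device for Seshadri constants \cite{AI,EKL}. The truncated equations in step (4) are Pukhlikov's hypertangent divisors \cite{Pu}. Slicing was applied to paucity problems in \cite{SkW,Wo2}.

\subsection{Discussion}
The circle method suggests that diagonal solutions should dominate as long as $s<k_1+\dots+k_t$. For $\bk=(1,\dots,t)$ this is a standard conjecture; see \cite{Wo3}. Theorems \ref{thm:many} and \ref{thm:like} fall well short of that range. Our argument needs $\Delta^{1/s}$ to be large, so a different idea seems necessary once $s$ is much larger than $\log\Delta$.

\section{Step 1: Conditional uniqueness and disjoint solutions}

Call a solution of \eqref{eq:system} in positive integers \emph{disjoint} if $x_i\ne y_{i'}$ for all $i,i'$. Let $N_s(X)$ count the disjoint solutions in $[1,X]^n$. The next lemma resembles the Newton--Girard uniqueness statement of \cite{AL}.

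\begin{lm}[Conditional uniqueness]\label{lm:unique}
\begin{enumerate}[label=(\alph*)]
\item If $z_1,\dots,z_m$ are distinct positive numbers and $e_1,\dots,e_m$ are distinct positive integers, then $\det(z_i^{e_l})\ne0$.
\item There are no disjoint solutions when $1\le s\le t$.
\end{enumerate}
\end{lm}

\begin{proof}
By Descartes' rule of signs, a non-zero real combination of $m$ monomials has at most $m-1$ positive zeros. This gives (a). Part (b) is Steinig's theorem \cite{St} that all positive solutions are diagonal when $s\le t$.
\end{proof}

In a non-diagonal solution, cancel pairs $x_i=y_{i'}$ until none is left. What remains is a disjoint solution in $s'\ge1$ pairs of variables, and $s'>t$ by (b). Hence
\begin{equation}\label{eq:reduce}
J_{s,\bk}(X)-T_s(X)\ll\sum_{s'=t+1}^sX^{s-s'}N_{s'}(X).
\end{equation}
From now on we assume $s>t$ and estimate $N_s(X)$.

\section{Step 2: Degree bounds for large subvarieties}

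Let $\Sigma\subset\C^n$ be the cone on which the Jacobian of the $t$ equations has rank less than $t$. If $z\in\Sigma$, then all coordinates of $z$ are roots of one non-zero combination of the monomials $\tau^{k_l-1}$. Such combinations are parametrized by $\PP^{t-1}$, so $\dim\Sigma\le t-1$. By Bertini's theorem,
\begin{equation}\label{eq:bertini}
\text{$t-1$ or more general hyperplanes cut $\PP V\subset\PP^{n-1}$ in a smooth variety,}
\end{equation}
and this variety is a complete intersection of multidegree $\bk$.

\begin{lm}[Above the middle dimension]\label{lm:lef}
Every irreducible $W\subset V$ with $\dim W>s$ has $\deg W\ge\Delta$. In particular, $V$ is irreducible of dimension $n-t$.
\end{lm}

\begin{proof}
Let $j=\dim W$. The projective closure of $W$ meets the hyperplane at infinity in an effective cycle of dimension $j-1$ and degree $\deg W$, supported on $\PP V$. Cut with $t-1$ general hyperplanes. We obtain a cycle of dimension $j-t>s-t$ and degree $\deg W$ on a smooth complete intersection $Y$ of dimension $2(s-t)$ and degree $\Delta$. Its codimension $\kappa$ satisfies $2\kappa<\dim Y$. By the Lefschetz hyperplane theorem, $H^{2\kappa}(Y,\Z)$ is generated by the $\kappa$-th power of the hyperplane class. Thus $\Delta$ divides $\deg W$.

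Every component of $V$ has dimension at least $n-t>s$, and by B\'ezout's theorem the degrees of the components add up to at most $\Delta$. So there is only one. It has dimension $n-t$ because it is not contained in $\Sigma$.
\end{proof}

\begin{lm}[Linear spaces]\label{lm:linear}
Let $k_t\ge3$. An affine subspace $U\subset V$ of dimension $s$ contains no disjoint solution.
\end{lm}

\begin{proof}
The linear span of $U$ lies in $V$, so it equals $U$ by Lemma \ref{lm:lef}. Choose $s$ of the coordinates, say $u_1,\dots,u_s$, that form a basis of the dual of $U$. The other coordinates are linear forms $v_1,\dots,v_s$ in these. With $d=k_t$ we have $\sum\pm u_i^d=\sum\pm v_i^d$. Taking Hessian determinants shows that $\prod u_i^{d-2}$ is a constant multiple of $\prod v_i^{d-2}$. So the $v_i$ are proportional to the $u_i$ in some order. Comparing coefficients, we find $i\neq i'$ with $\epsilon_iz_i^d+\epsilon_{i'}z_{i'}^d=0$ on $U$. At a positive point this forces $\epsilon_i=-\epsilon_{i'}$ and $z_i=z_{i'}$.
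\end{proof}

For a single equation we can go below the middle dimension. We use the following theorem of Brownawell and Masser \cite{BM}. Let $f_1+\dots+f_m=0$ be an identity of non-zero rational functions on a smooth projective curve of genus $g$, with no vanishing proper subsum. If their zeros and poles lie in a set of $\sigma$ points, then each $f_i/f_{i'}$ has degree at most $\binom{m-1}{2}(\sigma+\max\{0,2g-2\})$.

\begin{lm}[One equation]\label{lm:fermat}
Let $\bk=(d)$. If $W\subset V$ is irreducible, contains a disjoint solution, and has $\dim W>n/3$, then $\deg W\ge\sqrt{d/n^3}$.
\end{lm}

\begin{proof}
Partition the terms $\epsilon_iz_i^d$ into minimal blocks whose sums vanish on $W$. Because of the disjoint solution, each block has at least three terms. So there are at most $n/3$ blocks, and in one of them some ratio $z_i/z_{i'}$ is non-constant on $W$. On a general curve section of $W$, this block is still minimal and the ratio is still non-constant. With $e=\deg W$, the normalization of the curve has $2g-2\le e^2$, and we may take $\sigma\le(n+1)e$. Hence $d\le\frac12n^2((n+1)e+e^2)\le n^3e^2$.
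\end{proof}

\section{Step 3: Pigeonhole principle in residue classes}

\subsection{Configurations}
The iteration produces auxiliary varieties of bounded degree that depend on $X$. It is convenient to handle them by passing to a limit. Fix a non-principal ultrafilter on $\N$, and take all limits along it. Let $\K$ be the corresponding ultrapower of $\C$, an algebraically closed field. Let $\mathcal F$ be a family of finite subsets of $\Z^n$ that is closed under taking subsets.

\begin{defn}
A \emph{configuration} $S$ consists of non-empty sets $S_\nu\in\mathcal F$ and numbers $L_\nu\to\infty$ such that
$$
S_\nu\subset a_\nu+q_\nu\big(\Z\cap[-L_\nu,L_\nu]\big)^n
$$
for some $a_\nu\in\Z^n$ and integers $q_\nu\ge1$ with $|a_\nu|,q_\nu\le L_\nu^{O(1)}$. Let $\ol S\subset\K^n$ be the Zariski closure of the ultraproduct of the $S_\nu$. We set
$$
\delta(S)=\lim\frac{\log|S_\nu|}{\log L_\nu},\qquad b(j)=\sup\{\delta(S):\dim\ol S\le j\}.
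$$
\end{defn}

We usually drop the index $\nu$. Statements that depend on $\nu$ are meant for all $\nu$ in some set of the ultrafilter. The function $b$ is non-decreasing, and $b(0)=0$. Applying the definition to a hypothetical sequence of counterexamples, we get
\begin{equation}\label{eq:count}
|S|\ll X^{b(n)+\eps}\qquad\text{uniformly for }S\in\mathcal F\text{ with }S\subset[1,X]^n.
\end{equation}

The affine Hilbert function $h(D)$ of $\ol S$ is the limit of the dimension of the space of functions on $S_\nu$ given by polynomials of degree at most $D$. By Cramer's rule, the ideal of $\ol S$ is generated by \emph{moderate} polynomials, that is, polynomials whose coefficients are integers of size $L^{O(1)}$. An irreducible variety over $\K$ is an ultraproduct of irreducible complex varieties of the same dimension and degree \cite{DS}. So the lemmas of Step 2 apply to it.

We call $S$ \emph{generic} if $\ol S$ is irreducible and each of its proper closed subsets contains a proportion $o(1)$ of $S$. Given any $S$, choose a minimal closed set $W\subset\ol S$ that contains a positive limiting proportion of $S$. Then $S\cap W$ is generic, has closure $W$, and has the same $\delta$. Thus only generic configurations matter in the definition of $b$.

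Pila \cite{Pi} proved that an irreducible real variety of dimension $j\geq1$ and degree $e$ has $O_{n,e,\eps}(L^{j-1+1/e+\eps})$ integer points in $[-L,L]^n$. For generic $S$ with $\dim\ol S=j\ge1$, this gives
\begin{equation}\label{eq:pila}
\delta(S)\le j-1+\frac1{\deg\ol S}.
\end{equation}
In particular, $b(j)\le j$.

\subsection{The descent step}
The following theorem is the core of the argument.

\begin{thm}[Descent]\label{thm:descent}
Let $S$ be generic, $W=\ol S$, and $j=\dim W\ge1$. There is a number $\Lambda\in[(\deg W)^{1/j},\infty]$ with the following property. Let $0<\theta<1$, and let $P\in\Z[z]$ not vanish identically on $W$. Then there is a configuration $S'\subset S$ with
\begin{equation}\label{eq:descent}
\delta(S)\le\theta j+(1-\theta)\delta(S')
\end{equation}
such that $i=\dim\ol{S'}$ satisfies the following.
\begin{enumerate}[label=(\alph*)]
\item If $\theta\Lambda>1$, then $i<j$.
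\item If $i\ge1$, there are an algebraically closed field $\Omega$ of characteristic zero, an irreducible variety $A\subset\Omega^n$ of dimension $i$, and a point $\zeta\in A$ with $P(\zeta)\ne0$, such that
\begin{equation}\label{eq:sandwich}
\frac{\deg W}{2(2j\Lambda)^{j-i}}\le\frac{\deg A}{\mult_\zeta A}\le\theta^{-i}.
\end{equation}
Moreover, every polynomial in $\Z[z]$ that vanishes on $W$ vanishes on $A$.
\end{enumerate}
\end{thm}

We postpone the proof to the next section and first draw the consequence that we need.

\subsection{A dichotomy for the vanishing order}

\begin{prop}[Iterated descent]\label{prop:iterate}
Let $n\geq2$, $j_0\ge0$ and $c\ge1$ be integers, and let $0<\theta<1$. Suppose that every generic configuration with $\dim\ol S>j_0$ satisfies $\deg\ol S\ge2\theta^{-n}(2n^4)^c$. Then
$$
b(n)\le b(j_0)+\frac1n+\theta n\Big\lceil\frac nc\Big\rceil.
$$
\end{prop}

\begin{proof}
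Let $S$ be generic of dimension $j>j_0$, and take $P=1$ in Theorem \ref{thm:descent}.

If $\Lambda>n^3$, apply the theorem with $n^{-3}$ in place of $\theta$. Part (a) gives $\delta(S)\le n^{-2}+b(j-1)$.

If $\Lambda\le n^3$, apply it with $\theta$. Either $i=0$, or \eqref{eq:sandwich} gives $\deg W\le2\theta^{-n}(2n^4)^{j-i}$ and hence $i\le j-c$. So $\delta(S)\le\theta n+b(\max\{j-c,0\})$.

Induction on $j\ge j_0$ now yields $b(j)\le b(j_0)+(j-j_0)n^{-2}+\theta n\lceil(j-j_0)/c\rceil$.
\end{proof}

\section{Proof of Theorem \ref{thm:descent}}

\subsection{Vanishing orders at a generic point}
After renumbering the coordinates, there are moderate polynomials $f_1,\dots,f_{n-j}$ vanishing on $W$ whose Jacobian determinant $g$ with respect to $z_{j+1},\dots,z_n$ does not vanish identically on $W$. Where $g\ne0$, the functions $z_1,\dots,z_j$ are local coordinates on $W$. The corresponding derivations $\partial_1,\dots,\partial_j$ have as coefficients moderate polynomials divided by $g$.

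Order $\N_0^j$ first by $|\alpha|=\alpha_1+\dots+\alpha_j$ and then lexicographically, and denote this order by $\prec$. Let $h$ be the Hilbert function of $W$. For $D\ge1$, let $\mathbf m$ be a vector of $h(D)$ monomials that form a basis of the polynomials of degree at most $D$ on $W$. Define
$$
\Gamma_D=\big\{\alpha:\ \partial^\alpha\mathbf m\text{ is not in the $\K(W)$-span of the }\partial^\beta\mathbf m\text{ with }\beta\prec\alpha\big\}.
$$

\begin{lm}\label{lm:down}
We have $|\Gamma_D|=h(D)$. If $\alpha\in\Gamma_D$ and $\beta\le\alpha$ coordinatewise, then $\beta\in\Gamma_D$.
\end{lm}

\begin{proof}
A function on $W$ is determined by its Taylor series at a smooth point, so the vectors $\partial^\alpha\mathbf m$ have rank $h(D)$. For the second claim, suppose that $\partial^\beta\mathbf m$ is a combination of earlier derivatives. Applying $\partial_l$ to this relation shows that $\partial_l\partial^\beta\mathbf m$ is also a combination of earlier derivatives.
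\end{proof}

Put
$$
\omega(D)=\sum_{e=1}^De\big(h(e)-h(e-1)\big),\qquad\Lambda=\sup_{D\ge1}\frac1{\omega(D)}\sum_{\alpha\in\Gamma_D}|\alpha| .
$$
We have $\omega(D)\le Dh(D)$. As $D\to\infty$, we have $h(D)\sim\deg W\cdot D^j/j!$ and $\omega(D)\sim\frac j{j+1}Dh(D)$. Any $h$ distinct elements of $\N_0^j$ satisfy $\sum|\alpha|\ge(1-o(1))\frac j{j+1}(j!h)^{1/j}h$. It follows that $\Lambda\ge(\deg W)^{1/j}$.

Let $M_D$ be the square matrix $(\partial^\alpha\mathbf m)_{\alpha\in\Gamma_D}$. Its determinant is a moderate polynomial $\mathcal W_D$ divided by a power of $g$, and $\mathcal W_D$ does not vanish identically on $W$.

\subsection{Choice of the prime and the residue class}
Fix $D$. Since $S$ is generic, the integer
\begin{equation}\label{eq:good}
q\,g(z)P(z)\mathcal W_1(z)\cdots\mathcal W_D(z)
\end{equation}
is non-zero for all but a proportion $o(1)$ of the $z\in S$. It has size $L^{O_D(1)}$, so it then has $O_{D,\theta}(1)$ prime factors in $[L^\theta,2L^\theta]$. By averaging, there is a prime $p$ in this interval that does not divide \eqref{eq:good} for at least half of the $z\in S$. We call these points \emph{good}. Letting $D=D_\nu$ tend to infinity slowly enough, we may assume that the same $p$ and the same good points work for every fixed $D$.

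Modulo $p$, the good points are non-singular solutions of $f_1=\dots=f_{n-j}=0$. By B\'ezout's theorem they occupy $O(p^j)$ residue classes. Let $S'$ consist of the good points in a most popular class, and fix $z^0\in S'$. Then $S'$ is a configuration with parameters $z^0$, $qp$ and $L'=2L^{1-\theta}$. The bound $|S|\ll p^j|S'|$ gives \eqref{eq:descent}.

Let $\tau_l=z_l-z_l^0$ for $l\le j$. By the implicit function theorem, a polynomial with coefficients in $\Z_{(p)}$ has a Taylor series at $z^0$ in $\Z_{(p)}[[\tau]]$. By Hensel's lemma, this series converges $p$-adically to the value of the polynomial at each point of $S'$.

The matrix $M_D(z^0)$ is invertible over $\Z_{(p)}$. So for $\alpha\in\Gamma_D$ there is a $p$-integral polynomial $F_\alpha$ of degree at most $D$ whose Taylor coefficient at $\beta\in\Gamma_D$ is $1$ for $\beta=\alpha$ and $0$ otherwise. The Taylor coefficients at $\beta\notin\Gamma_D$ with $\beta\prec\alpha$ vanish as well. Indeed, by the definition of $\Gamma_D$, the $\alpha$-entry of $(\partial^\beta\mathbf m)M_D^{-1}$ is identically zero on $W$. Thus
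\begin{equation}\label{eq:F}
F_\alpha=\tau^\alpha+\text{(terms later in the order $\prec$)},
\end{equation}
and $p^{|\alpha|}$ divides $F_\alpha(z)$ for all $z\in S'$. Every $p$-integral polynomial of degree at most $D$ agrees on $W$ with a $p$-integral combination of the $F_\alpha$, because the coefficients of this combination are Taylor coefficients.

\subsection{The determinant}
Let $h'$ be the Hilbert function of $\ol{S'}$, and define $\omega'$ from $h'$ as above. Fix $D$ and write $\xi=(z-a)/q$. Proceeding by increasing degree, choose $h'(D)$ monomials in $\xi$ that form a basis of the polynomial functions of degree at most $D$ on $S'$. Their degrees add up to $\omega'(D)$, and they are $p$-integral polynomials in $z$ because $p\nmid q$. Choose $h'(D)$ points of $S'$ for which the evaluation matrix $\mathcal E$ is non-singular. Its determinant is a non-zero integer of size at most $h'(D)!\,L^{\omega'(D)}$. Therefore
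\begin{equation}\label{eq:det}
v_p(\det\mathcal E)\le\omega'(D)/\theta+o(1).
\end{equation}

If $i=j$, then $\ol{S'}=W$. Expanding the monomials in the $F_\alpha$, we get $v_p(\det\mathcal E)\ge\sum_{\alpha\in\Gamma_D}|\alpha|$. As $D$ is arbitrary, \eqref{eq:det} gives $\theta\Lambda\le1$. This proves (a).

\subsection{The upper bound in \eqref{eq:sandwich}}
Let $i\ge1$, and define $e'$ by $h'(D)\sim e'D^i/i!$. Let $\mathcal O$ be the ultraproduct of the rings $\Z_{(p)}$. This is a local ring. Its residue field is the ultraproduct of the fields $\mathbb F_p$, which has characteristic zero. Let $\Omega$ be an algebraic closure of that field, and let $\zeta$ be the reduction of $z^0$. Then $P(\zeta)\ne0$ and $\ol g(\zeta)\ne0$, where the bar denotes reduction.

Let $I\subset\mathcal O[z]$ be the ideal of polynomials vanishing on $S'$. Let $Y\subset\mathbb A^n_\Omega$ be the scheme defined by the reduction of $I$. The polynomials of degree at most $D$, taken modulo $I$, form a free $\mathcal O$-module of rank $h'(D)$. So the Hilbert function of $Y$ is at most $h'$. In particular, $\dim Y\le i$.

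Let $\chi(E)=\dim_\Omega\mathcal O_{Y,\zeta}/\mathfrak m_\zeta^E$. By Nakayama's lemma, the $\mathcal O$-module $\mathcal O[z]/(I+(z-z^0)^E)$ is generated by $\chi(E)$ elements. Elements of the ideal $(z-z^0)^E$ take values divisible by $p^E$ on $S'$. Hence at most $\chi(E)$ of the elementary divisors of $\mathcal E$ fail to be divisible by $p^E$. Summing over $E$ and using \eqref{eq:det}, we obtain
\begin{equation}\label{eq:samuel}
\sum_{E\ge1}\max\{h'(D)-\chi(E),0\}\le\omega'(D)/\theta .
\end{equation}

We have $\chi(E)\sim\mu E^{i'}/i'!$, where $i'\le i$ and $\mu$ are the dimension and multiplicity of $Y$ at $\zeta$. If $i'<i$, then the left side of \eqref{eq:samuel} grows faster than $Dh'(D)$, which is impossible. So $i'=i$, and the left side is asymptotic to $\frac i{i+1}(e'/\mu)^{1/i}Dh'(D)$. It follows that $e'\le\theta^{-i}\mu$.

Let $A$ run over the $i$-dimensional components of $Y$, with multiplicities $m_A$. Then $\sum m_A\deg A\le e'$ and $\sum m_A\mult_\zeta A=\mu$. So some component satisfies $\deg A\le\theta^{-i}\mult_\zeta A$. We fix it. The reduction of any element of $I$ vanishes on $A$, which gives the last assertion of (b).

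\subsection{The lower bound in \eqref{eq:sandwich}}
We may assume $\Lambda<\infty$. The variety $A$ lies in $\{\ol f_1=\dots=\ol f_{n-j}=0\}$, whose completed local ring at $\zeta$ is $\Omega[[\tau]]$. Let $\mathfrak a\subset\Omega[[\tau]]$ be the ideal of $A$. Let $\mathcal M$ be the set of exponents that do not occur as the $\prec$-least exponent of an element of $\mathfrak a$. The number of $\alpha\in\mathcal M$ with $|\alpha|<E$ is the Hilbert--Samuel function of $A$ at $\zeta$.

Since $\mathcal M$ is the complement of a monomial ideal, it is a finite disjoint union of sets $\beta+\N_0^K$. Here $K\subset\{1,\dots,j\}$, and $\N_0^K$ denotes the vectors supported on $K$. By the previous paragraph, exactly $\mult_\zeta A$ of these sets have $|K|=i$.

For these sets, consider the polynomials $\tau^\beta\ol F_\alpha$ with $\alpha\in\Gamma_D\cap\N_0^K$. By \eqref{eq:F}, their least exponents are distinct elements of $\mathcal M$. So they are linearly independent on $A$. Their degrees are at most $D+O(1)$, and therefore
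\begin{equation}\label{eq:lower}
(1+o(1))\deg A\,\frac{D^i}{i!}\ge\mult_\zeta A\cdot\min_{|K|=i}|\Gamma_D\cap\N_0^K| .
\end{equation}

By the definition of $\Lambda$, at least half of the $\alpha\in\Gamma_D$ satisfy $|\alpha|\le2\Lambda D$. Such an $\alpha$ is determined by its part on $K$, which lies in $\Gamma_D$ by Lemma \ref{lm:down}, and by its other $\kappa=j-i$ entries. Hence
$$
\frac{h(D)}2\le|\Gamma_D\cap\N_0^K|\binom{\lfloor2\Lambda D\rfloor+\kappa}{\kappa}.
$$
We insert this into \eqref{eq:lower} and let $D\to\infty$ to find
$$
\frac{\deg A}{\mult_\zeta A}\ge\frac{\deg W}{2\binom j\kappa(2\Lambda)^\kappa}.
$$
Since $\binom j\kappa\le j^\kappa$, the proof of Theorem \ref{thm:descent} is complete.\qed

\section{Step 4: Initial estimate in dimension $s$}

In this section, $\mathcal F$ is the family of finite sets of disjoint solutions. Lemma \ref{lm:linear} and \eqref{eq:pila} show that
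\begin{equation}\label{eq:half}
b(s)\le s-\tfrac12\qquad\text{whenever }k_t\ge3 .
\end{equation}
Theorem \ref{thm:many} needs a larger saving, which we get from conditional uniqueness.

\begin{prop}[Initial estimate]\label{prop:initial}
There is an absolute constant $c_0>0$ such that $b(s)\le s-c_0t^3/s^2$ for all sufficiently large $t$ and all $t<s\le t\log t$.
\end{prop}

\subsection{Directions of high contact}
The hypothesis of the next lemma says that any $2u$ coordinates of a solution of a linear system are determined by the remaining ones.

\begin{lm}\label{lm:contact}
Let $\Omega$ be algebraically closed of characteristic zero. Let $\mathcal R\subset\Omega^m$ be the row space of a $2u\times m$ matrix, with $m\ge2u$, all of whose maximal minors are non-zero. If $uE>m$, then
$$
B=\Big\{v\in\Omega^m:\ \sum_{i=1}^m\gamma_iv_i^e=0\ \text{ for all }\gamma\in\mathcal R\text{ and }1\le e\le E\Big\}
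$$
has dimension at most $(m-u)/2$.
\end{lm}

\begin{proof}
Let $v^0$ be a smooth point of a component $B_0$ of $B$. The elements of $\mathcal R$ whose first $u$ entries vanish form a space of dimension $u$. Consider polynomials of degree less than $E$ in one variable with coefficients in this space. Since $uE>m$, there is a non-zero one, $R=(R_1,\dots,R_m)$, with $R_i(v_i^0)=0$ for all $i$.

Let $K=\{i:R_i\ne0\}$. Then $|K|\le m-u$. The complement of $K$ has fewer than $2u$ elements, because a non-zero element of $\mathcal R$ has fewer than $2u$ zero entries. By the hypothesis on minors, the projection to $\Omega^K$ is injective on $\mathcal R^\perp$, which contains $B$. So we may regard $B_0$ as a subvariety of $\Omega^K$ that is smooth at $v^0$.

Let $\widetilde R_i$ be the antiderivative of $R_i$ without constant term. The polynomial $f(v)=\sum_{i\in K}\widetilde R_i(v_i)$ vanishes on $B_0$, and $v^0$ is an isolated critical point of $f$ in $\Omega^K$. Let $g_1,\dots,g_\kappa$ be local equations of $B_0$ at $v^0$ with independent differentials, and write $f=\sum g_l\phi_l$. Since $df(v^0)=0$, all $\phi_l$ vanish at $v^0$. Now $df$ vanishes on $\{g_l=\phi_l=0\text{ for all }l\}$, a set of dimension at least $|K|-2\kappa$ at $v^0$. Hence $2\kappa\ge|K|$, that is, $\dim B_0\le|K|/2$.
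\end{proof}

\subsection{Proof of Proposition \ref{prop:initial}}
Set
$$
u=\lfloor t/4\rfloor,\qquad E=\lfloor n/u\rfloor+1,\qquad\theta=\exp\Big(-\frac u{10Es}\Big).
$$
We use only the $2u$ largest exponents. They all exceed $t/2$, and $t/2\ge E$ for large $t$.

Let $S$ be generic, with closure $W$ of dimension $1\le j\le s$. Merge the coordinates that agree identically on $W$. This leaves $m\le n$ coordinates $z_1,\dots,z_m$, which satisfy $\sum_iw_iz_i^{k_l}=0$ with integer weights $w_i$. Disjointness guarantees that $w_i\ne0$. At most points of $S$, these $m$ coordinates are distinct. So Lemma \ref{lm:unique}(a) shows that $m>t$, and that the product $P$ of all maximal minors of the $2u\times m$ matrix $(w_iz_i^{k_l})$ does not vanish identically on $W$.

Apply Theorem \ref{thm:descent} with this $\theta$ and $P$. We claim that $\dim\ol{S'}<s-u/4$. Suppose not, and let $A$ and $\zeta$ be as in part (b). The merged coordinates also agree on $A$, so we regard $A$ as a subvariety of $\Omega^m$. Since $P(\zeta)\neq0$, all $\zeta_i$ are non-zero, and we can write $z_i=\zeta_i(1+v_i)$. For each of our $2u$ exponents $k$ and for $1\le e\le E$, define
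$$
G_{k,e}(v)=\sum_{r=1}^e\binom kr\sum_{i=1}^mw_i\zeta_i^kv_i^r .
$$
This is a truncation of the Taylor expansion of an equation of $A$. It has degree at most $e$, and on $A$ it vanishes to order at least $e+1$ at $\zeta$. The common zero set of all $G_{k,e}$ is the set $B$ of Lemma \ref{lm:contact} for the matrix $(w_i\zeta_i^k)$. So its dimension is at most $j_1=\lfloor s-u/2\rfloor$.

The powers $G_{k,e}^{E!/e}$ have degree at most $E!$ and order at least $E!(1+1/E)$ on $A$. Take $\dim A-j_1$ general linear combinations of them, and $j_1$ general hyperplanes through $\zeta$. These cut $A$ in a finite set. The intersection multiplicity at $\zeta$ is at least $\mult_\zeta A$ times the product of the orders \cite[Corollary 12.4]{Fu}. By B\'ezout's theorem, it is at most $\deg A$ times the product of the degrees. Since $\dim A-j_1\ge u/4$, we get
$$
\frac{\deg A}{\mult_\zeta A}\ge\Big(1+\frac1E\Big)^{u/4}\ge e^{u/(8E)}>\theta^{-s}.
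$$
This contradicts \eqref{eq:sandwich} and proves the claim.

Now \eqref{eq:descent} gives $\delta(S)\le s-(1-\theta)u/4$. As $E\asymp s/t$, we have $1-\theta\asymp t^2/s^2$, and the proposition follows.\qed

\section{Step 5: Iteration and conclusion}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $s=t+1$, and note that $\Delta\ge10$ implies $k_t\ge3$. By \eqref{eq:reduce}, it suffices to bound $N_s(X)$.

\emph{Slicing.} By \eqref{eq:bertini}, we can choose linear forms $\lambda_1,\dots,\lambda_t$ with integer coefficients such that $\lambda_1(1,\dots,1)\ne0$ and
$$
\mathcal C=\PP V\cap\{\lambda_1=\dots=\lambda_t=0\}\subset\PP^{t+1}
$$
is a smooth complete intersection curve. It is irreducible of degree $\Delta$. Its canonical bundle is $\mathcal O(\sum_l(k_l-1)-2)$. Since $\Delta\le2^{\sum(k_l-1)}$, we have $\sum_l(k_l-1)\ge4$, so the genus is at least $2$. By Faltings' theorem \cite{Fa}, the set $\mathcal C(\Q)$ is finite.

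\emph{Lines.} For $v\in\mathcal C(\Q)$, let $Z_v=\{z:z+\C v\subset V\}$. We claim that $Z_v\ne V$. Otherwise $U+\C v\subset V$ for each diagonal space $U$, and Lemma \ref{lm:lef} forces $v\in U$. The diagonal spaces have only the multiples of $(1,\dots,1)$ in common, and these are excluded by $\lambda_1(v)=0$. This proves the claim.

Since $V$ is irreducible of dimension $s+1$, it follows that $\dim Z_v\le s$. By \eqref{eq:half} and \eqref{eq:count}, the union $Z$ of the finitely many $Z_v$ contains $O(X^{t+1/2+\eps})$ disjoint solutions in $[1,X]^n$.

\emph{The remaining solutions.} Now let $\mathcal F$ consist of the finite sets of disjoint solutions outside $Z$ on which $\lambda_1,\dots,\lambda_t$ are constant. Let $S$ be a generic configuration. The points at infinity of $\ol S$ lie on $\mathcal C$. So $\dim\ol S\le2$, and $\deg\ol S\ge\Delta$ if the dimension is $2$.

The closure $\ol S$ cannot be a line. Indeed, the direction of this line would be a rational point of $\mathcal C$, and then $S\subset Z$. Hence $b(1)\le\frac12$ by \eqref{eq:pila}. If $\dim\ol S=2$, then $\Lambda\ge\sqrt\Delta$, and Theorem \ref{thm:descent}(a) gives $\delta(S)\le2\theta+\frac12(1-\theta)$ for every $\theta\in(\Delta^{-1/2},1)$. Thus
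$$
b(n)=b(2)\le\frac12+\frac3{2\sqrt\Delta}.
$$
The vector $(\lambda_1,\dots,\lambda_t)$ takes $O(X^t)$ values on the integer points of $[1,X]^n$. Applying \eqref{eq:count} for each value completes the proof.
\end{proof}

In the last two proofs, $\mathcal F$ is again the family of all finite sets of disjoint solutions.

\begin{proof}[Proof of Theorem \ref{thm:many}]
Let $\rho=\log t/\log\log t$ and $t<s\le t\rho/10$. We apply Proposition \ref{prop:iterate} with
$$
j_0=s,\qquad\theta=(\log t)^{-4},\qquad c=\lfloor t/30\rfloor .
$$
For large $t$ we have $\theta^{-n}\le t^{4t/5}$ and $2n^4\le t^5$. Hence $2\theta^{-n}(2n^4)^c\le2t^{29t/30}\le t!\le\Delta$, and the hypothesis follows from Lemma \ref{lm:lef}. Together with Proposition \ref{prop:initial}, we obtain
$$
b(n)\le s-\frac{100c_0t}{\rho^2}+O\Big(\frac{t\rho^2}{(\log t)^4}\Big)
$$
with an absolute implied constant. The saving has order $t(\log\log t)^2/(\log t)^2$, while the error is $o(t/(\log t)^2)$. So $b(n)<s-t/(\log t)^2$ for large $t$, and $N_s(X)\ll X^{s-t/(\log t)^2}$ by \eqref{eq:count}. This holds for every $s$ in the range, so \eqref{eq:reduce} finishes the proof.
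\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:like}]
Let $2\le s'\le s$, and consider the equation in $n=2s'$ variables. We apply Proposition \ref{prop:iterate} with $j_0=\lfloor n/3\rfloor$ and $c=\lceil n/\log(2n^4)\rceil$. Then $(2n^4)^c\le2n^4e^n$, and $\lceil n/c\rceil\le C_1\log s$ for an absolute constant $C_1\ge2$. Take $\theta=(100C_1\log s)^{-1}$. By Lemma \ref{lm:fermat}, the hypothesis of the proposition holds if
$$
\sqrt{d/n^3}\ge4n^4e^n(100C_1\log s)^n .
$$
This follows from $d\ge(C\log s)^{4s}$ when $C$ is large enough. We conclude that
$$
b(n)\le\Big\lfloor\frac n3\Big\rfloor+\frac1n+\frac n{100}<\frac n2-\frac12,
$$
where the last inequality holds for every even $n\ge4$. Hence $N_{s'}(X)\ll X^{s'-1/2}$, and the theorem follows from \eqref{eq:reduce}.
\end{proof}

\appendix

\section{Proof of Corollary \ref{cor:all}}
Theorem \ref{thm:main} covers $\Delta\ge10$. There are eighteen tuples with $\Delta\le9$ and $k_t\ge3$, and paucity with $s=t+1$ is known for each of them:
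\begin{itemize}
\item for $(k)$ with $3\le k\le9$, see \cite{HB};
\item for $(1,k)$ with $4\le k\le9$, see \cite{SkW,Sa2};
\item for $(1,3)$ and $(1,2,3)$, see \cite{VW1};
\item for $(2,3)$ and $(2,4)$, see \cite{Wo2} and \cite{TW};
\item for $(1,2,4)$, see \cite{SkW,VW2}.
\end{itemize}
For the remaining tuples $(1)$, $(2)$ and $(1,2)$, it is classical that $J_{t+1,\bk}(X)$ has order $X^3$, $X^2\log X$ and $X^3\log X$, respectively. So paucity fails for these.\qed

\section{Proof of Corollary \ref{cor:finite}}
If $t$ is large in terms of $r$, then Theorem \ref{thm:many} applies to $s=t+r$ for all exponents. For each of the finitely many other values of $t$, condition \eqref{eq:SW} holds as soon as $k_t$ is large, and then paucity follows from \cite[Theorem 5.2]{SW}. Only finitely many tuples are left.\qed

\end{document}
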